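\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\s}{\mathfrak{s}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Homogeneous asymptotically harmonic manifolds]
{Homogeneous asymptotically harmonic manifolds\\ and Killing fields of constant length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a homogeneous asymptotically harmonic manifold is a Euclidean space, a real hyperbolic space, or a Damek--Ricci space. In particular, it is harmonic. J.~Heber obtained this list under the additional assumption that the metric is Einstein. Killing fields of constant length reduce the problem to one-dimensional extensions of nilpotent groups. These are then treated through the behaviour of a Busemann function at the ideal boundary.

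\vspace{2mm}\noindent 2020 Mathematics Subject Classification: 53C25, 53C30, 22E25, 35H10.

\vspace{2mm}\noindent Key words and phrases: asymptotically harmonic manifolds, homogeneous Riemannian manifolds, Killing fields of constant length, Damek--Ricci spaces, Busemann functions.
\end{abstract}

\maketitle

\section{Introduction, notation and auxiliary facts}

Throughout, manifolds are connected and geodesics are parametrized by arc length $u$. We begin with the two classes of spaces that will be compared.

\begin{definition}
Let $(M,g)$ be complete, simply connected and without conjugate points. The stable Jacobi tensor $E_\gamma$ of a geodesic $\gamma$ is the limit, as $T\to\infty$, of the normal Jacobi tensors equal to $\Id$ at $u=0$ and to $0$ at $u=T$. The manifold is {\bf asymptotically harmonic} if there is a constant $h\ge0$ such that $\det E_\gamma(u)=e^{-hu}$ for all $\gamma$ and $u$. Thus all horospheres have mean curvature $h$.
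\end{definition}

\begin{definition}\label{DR}
Let $\s=\R A\oplus\n_1\oplus\n_2$ be an orthogonal decomposition of a metric Lie algebra with $[\n_1,\n_1]=\n_2\neq0$ and $[\n_1\oplus\n_2,\n_2]=0$. Suppose that $\ad_A$ equals $c\Id$ on $\n_1$ and $2c\Id$ on $\n_2$, where $c>0$. For $Z\in\n_2$ define $J_Z:\n_1\to\n_1$ by $(J_ZX,Y)=([X,Y],Z)$. If $J_Z^2=-4c^2|Z|^2\Id$ for all $Z$, then the simply connected group of $\s$, with its left-invariant metric, is a {\bf Damek--Ricci space}.
\end{definition}

Asymptotically harmonic manifolds were introduced by F.~Ledrappier \cite{Led}. They include all noncompact simply connected complete harmonic manifolds. Examples are the Euclidean spaces, the real hyperbolic spaces and, by a theorem of E.~Damek and F.~Ricci \cite{DaRi}, the spaces of Definition~\ref{DR}. The last family contains the remaining noncompact symmetric spaces of rank one, see \cite{BTV}.

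A basic question is whether every asymptotically harmonic manifold is harmonic. The answer is positive for universal coverings of closed negatively curved manifolds \cite{FL,BFL,BCG}, and in dimension three when $h>0$ \cite{HKS,SS}. Further results can be found in \cite{CaSa,KP,Zim}. In the homogeneous case, J.~Heber \cite{Heb} proved that an asymptotically harmonic {\it Einstein} manifold is one of the above examples. Since harmonic manifolds are Einstein, this classified the homogeneous harmonic manifolds (see also Y.~Nikolayevsky \cite{Nikol} for nonpositive curvature). Asymptotically harmonic manifolds are not known to be Einstein in general, and as far as we know, the question has remained open for homogeneous manifolds.

\medskip
We answer it by removing the Einstein assumption (Theorem~\ref{main}). The starting point is an idea of Yu.G.~Nikonorov \cite{Nik}. For geodesic orbit manifolds, he used the correspondence between geodesic orbits of a Killing field and critical points of its length to show that an abelian ideal consists of fields of constant length. When the Ricci curvature is nonpositive, these fields are parallel and split off. We show that this scheme also works when the absence of conjugate points replaces both hypotheses, provided that the ideal is bounded (Theorem~\ref{ideal}). Together with a formula for $h$ along geodesic orbits, it reduces the problem to groups $N\rtimes\R$ with $N$ nilpotent.

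On such a group the Einstein condition allows one to assume that the generator of $\R$ acts by a self-adjoint operator. We do not have this, and we study the equations $|\nabla b|=1$, $\Delta b=h$ for a Busemann function $b$ near the ideal boundary instead. Two ideas there are borrowed from other fields. One is the use of resonant exponents in the expansion of eigenfunctions, as in C.R.~Graham and M.~Zworski \cite{GZ}. The other is that eigenfunctions with a complex parameter obstruct analytic regularity, as in the work of B.~Helffer \cite{Hel}, Pham The Lai and D.~Robert \cite{PR}, and M.~Christ \cite{Chr}.

\medskip
The Busemann function of a geodesic $\gamma$ is $b_\gamma=\lim_{T\to\infty}\bigl(d(\cdot,\gamma(T))-T\bigr)$. On a complete simply connected manifold without conjugate points it is of class $C^1$, and $|\nabla b_\gamma|=1$. The integral curve of $-\nabla b_\gamma$ starting at $x$ is the limit of the segments from $x$ to $\gamma(T)$ \cite{Esch}.

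\begin{lemma}\label{bus}
On a homogeneous asymptotically harmonic manifold, every Busemann function $b$ is real analytic and satisfies $\Delta b=h$.
\end{lemma}

\begin{proof}
The mean curvature of the sphere of radius $T$ with a given unit normal decreases to $h$ as $T\to\infty$. By Dini's theorem the convergence is locally uniform in the normal. Hence $\Delta b=h$ in the sense of distributions. The metric is analytic, so elliptic regularity applies.
\end{proof}

Recall that the orbit of a Killing field $X$ through a point $x$ with $X(x)\neq0$ is a geodesic exactly when $x$ is a critical point of $g(X,X)$, see \cite[Lemma 4]{Nik}. The next lemma is an infinitesimal form of a known property of axes of isometries, cf.~\cite{CrSc}.

\begin{lemma}\label{crit}
Let $X$ be a Killing field on a complete simply connected manifold without conjugate points. Let $x$ be a critical point of $g(X,X)$ with $X(x)\ne0$. Then $x$ is a global minimum point of $|X|$. If it is also a global maximum point, then $X$ is parallel.
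\end{lemma}

\begin{proof}
Assume $|X(x)|=1$, and let $b$ be the Busemann function of the orbit of $x$. The flow of $X$ translates this geodesic, so $Xb=-1$ and $|X|\ge1$ everywhere. If $x$ is a global maximum point, then $|X|\equiv1$ and $X=-\nabla b$. In this case $\nabla X$ is both symmetric and skew-symmetric.
\end{proof}

\begin{lemma}[cf.~\cite{Heb}]\label{solv}
A simply connected homogeneous manifold $M$ without conjugate points is isometric to a solvable Lie group with a left-invariant metric.
\end{lemma}

\begin{proof}
Let $G$ be the connected isometry group and $G_1$ a Levi subgroup. Suppose that $z\in G_1$ is nontrivial and central in $G$. Then $z$ has constant displacement $c>0$, so it translates a geodesic. The Busemann function $b$ of this geodesic satisfies $b(zx)=b(x)-c$. Hence $-\nabla b$ points from $x$ to $zx$ at every $x$, and is $G$-invariant. Therefore $a\mapsto b(ax)-b(x)$ is a homomorphism $G\to\R$ that does not vanish at $z$. This is impossible, because $G_1$ is perfect.

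So $\Ad_G$ is faithful on $G_1$, and the factor $K$ in an Iwasawa decomposition of $G_1$ is compact. Since $M$ is contractible, the isotropy groups are maximal compact in $G$, and $K$ fixes a point. Thus the radical of $G$ and the solvable Iwasawa factor generate a transitive solvable group. A simply connected Riemannian solvmanifold has a simply transitive solvable group of isometries \cite{GW}.
\end{proof}

For a metric Lie algebra $\s$ we denote the transpose of an operator by $*$. In the left-invariant frame the geodesic equation is $X'=\ad_X^*X$.

\begin{lemma}\label{spec}
Let a left-invariant metric on a Lie group be asymptotically harmonic, and let $X$ be a unit vector in its Lie algebra $\s$ with $\ad_X^*X=0$. Then $2h=\sum|\re\lambda|$, where $\lambda$ runs over the eigenvalues, with multiplicities, of the operator
$$
(v,y)\mapsto\bigl(y-[X,v],\ \ad_X^*y+\ad_y^*X\bigr)\quad\text{on }\s\oplus\s .
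$$
\end{lemma}

\begin{proof}
This operator defines the Jacobi equation along $\exp(uX)$ in the left-invariant frame. Its flow preserves the Wronskian, so its spectrum is symmetric about $0$. The tangential fields contribute only the eigenvalue $0$.

Among the normal fields, the stable ones form an invariant Lagrangian subspace, on which the operator has trace $-h$. Since the curvature is bounded, every normal Jacobi field that is bounded for $u\ge0$ is stable \cite{Eb}. So this Lagrangian subspace contains the generalized eigenspaces with $\re\lambda<0$. It therefore lies in their skew-orthogonal complement, which is the sum of the generalized eigenspaces with $\re\lambda\le0$. Hence $-h$ is the sum of the negative real parts.
\end{proof}

We also need two results from analysis.

\begin{prop}[\cite{Hor,Bony}]\label{bony}
Let $Y_1,\dots,Y_m$ be left-invariant fields that generate the Lie algebra of a connected Lie group. Every distribution solution of $\sum Y_i^2\varphi=0$ on a connected open set is smooth. If it attains its minimum, then it is constant.
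\end{prop}

\begin{prop}[\cite{Sj}, Section 3]\label{sjo}
Let $P$ be a differential operator on $\R^n$ whose Weyl symbol is a complex quadratic form with positive definite real part. Then $P$ has compact resolvent on $L^2(\R^n)$, and its spectrum is nonempty.
\end{prop}

\section{Main results}

We start with a counterpart of \cite[Theorem 1]{Nik}.

\begin{theorem}\label{ideal}
Let a connected Lie group $G$ of isometries act transitively on a simply connected manifold $M$ without conjugate points. Let $\mathfrak a$ be an abelian ideal of its Lie algebra on which $\Ad(G)$ has bounded orbits. Then every Killing field $X\in\mathfrak a$ has constant length and is parallel.
\end{theorem}

\begin{proof}
The closure $C$ of $\Ad(G)$ in $GL(\mathfrak a)$ is compact. Fix $o\in M$ and $X\neq0$, and choose $Y\in C\cdot X$ with $|Y(o)|$ maximal. Since $|Y(ao)|=|(\Ad(a^{-1})Y)(o)|$ for $a\in G$, the length of $Y$ is maximal at $o$. By Lemma~\ref{crit}, $Y$ is parallel. The parallel fields in $\mathfrak a$ form a $C$-invariant subspace, so $X$ is parallel too.
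\end{proof}

The remainder of the paper is the proof of the following classification.

\begin{theorem}\label{main}
A homogeneous Riemannian manifold is asymptotically harmonic if and only if it is a Euclidean space, a real hyperbolic space, or a Damek--Ricci space.
\end{theorem}

\begin{corollary}
Every homogeneous asymptotically harmonic manifold is harmonic, and in particular Einstein.
\end{corollary}

\begin{remark}
We make no assumption on the sign of the curvature. The proof uses neither the classification in \cite{Heb} nor the structure theory of Einstein solvmanifolds. Its last step, a computation of Jacobi fields along a geodesic tangent to the center of $N$, follows the idea of \cite{Heb}.
\end{remark}

The listed spaces are harmonic, so only necessity has to be proved. Let $M$ be homogeneous, asymptotically harmonic and {\bf not flat}.

\begin{prop}\label{heintze}
The manifold $M$ is a Lie group with a left-invariant metric whose Lie algebra is an orthogonal sum $\R A\oplus\n$. Here $|A|=1$, $\n$ is a nilpotent ideal, all eigenvalues of $D=\ad_A|_\n$ have positive real part, and $h=\trace D$.
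\end{prop}

\begin{proof}
Write $M=\R^l\times M'$, where $M'$ has no Euclidean de Rham factor. Then $M'$ is homogeneous and asymptotically harmonic with the same $h$. By Lemma~\ref{solv} it is a solvable group. Let $\s$ be its Lie algebra, let $\n=[\s,\s]$, and let $\lambda_j:\s\to\mathbb C$ be the weights of the adjoint representation. They vanish on $\n$. For every unit vector $A\perp\n$ we have $\ad_y^*A=0$ for all $y$, and Lemma~\ref{spec} gives
\begin{equation}\label{hsum}
h=\sum_j|\re\lambda_j(A)|.
\end{equation}

Suppose that $h=0$. Then all weights are imaginary. A minimal ideal of $\s$ is abelian, has dimension at most two, and the group acts on it by rotations. Theorem~\ref{ideal} gives a nonzero parallel field on $M'$, a contradiction. So $h>0$. This forces $l=0$, since geodesics in $\R^l$ have flat Jacobi equation. The right side of \eqref{hsum} is piecewise linear in $A$ and is a positive constant on the unit sphere of $\n^\perp$. Hence $\n^\perp=\R A$.

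Suppose that the eigenvalues of $D$ on $\n/[\n,\n]$ do not all lie in one of the half-planes $\pm\re\lambda>0$. Then for some nonzero $X\in\n$ orthogonal to $[\n,\n]$, the function $V(t)=|e^{tD^*}X|^2$ is periodic or proper. So we may assume that $|X|=1$ and that $V$ has a minimum at $t=0$. Then $\ad_X^*X=-\frac12V'(0)A=0$. The operator $y\mapsto\ad_X^*y+\ad_y^*X$ sends
$$
A\mapsto D^*X,\qquad D^*X\mapsto-\tfrac12V''(0)A .
$$
Modulo these two vectors it coincides with the nilpotent operator $\ad_X^*$. Since $V''(0)\ge0$, all eigenvalues in Lemma~\ref{spec} are imaginary. This contradicts $h>0$.

Thus, after a choice of the sign of $A$, the eigenvalues of $D$ have positive real part on $\n/[\n,\n]$, and hence on $\n$. Now \eqref{hsum} gives $h=\trace D$.
\end{proof}

We rescale the metric so that {\bf the least real part of an eigenvalue of $D$ is $1$}. If $\dim\n=1$, then $M$ is a hyperbolic plane, so let $\dim\n\ge2$.

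We identify the group $N$ with $\n$ by the exponential map, and $M$ with $N\times\R$ by $(x,t)\mapsto x\exp(tA)$. Put $\delta_t=e^{tD}$. Left translations of $N$ and the maps $(x,t)\mapsto(\delta_ax,t+a)$ are isometries. Elements of $\n$ act on functions as left-invariant fields on $N$. For an orthonormal basis $(Y_i)$ of $\n$ and $p\in\n^*$ put
$$
\Delta_t=\sum_i(\delta_tY_i)^2,\qquad G_t(p,p)=\sum_ip(\delta_tY_i)^2 .
$$
We also regard $G_t$ as a map $\n^*\to\n$. The volume form of $M$ is $e^{-ht}dx\,dt$, the Laplacian is $\Delta=\partial_t^2-h\partial_t+\Delta_t$, and the geodesics are given by
\begin{equation}\label{geod}
x^{-1}\dot x=G_tp,\quad \dot p=p\circ\ad_{G_tp},\quad
\ddot t=-\tfrac12(\partial_tG_t)(p,p),\quad \dot t^2+G_t(p,p)=1 .
\end{equation}

From now on $b$ is the Busemann function of the geodesic $u\mapsto(0,-u)$. Put $\beta=b+t$ and $F=b(\cdot,0)$. By Lemma~\ref{bus},
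\begin{equation}\label{beta}
\Delta\beta=0,\qquad|\nabla\beta|^2=2\partial_t\beta,\qquad\beta(x,t)=2t+F(\delta_{-t}x).
\end{equation}
Write $D=D_0+D_1+D_2$ as a sum of commuting derivations, where $D_0$ is diagonalizable over $\R$, $D_1$ is semisimple with imaginary spectrum, and $D_2$ is nilpotent. Let $\n_j$ be the eigenspace of $D_0$ with eigenvalue $j$. Let $k\ge0$ be the largest integer with $D_2^k\n_1\ne0$.

\begin{lemma}\label{bdry}
As $t\to-\infty$, we have $\partial_t\beta=O(t^{2k}e^{2t})$ and $d_xb=O(1)$, locally uniformly on $N\setminus\{0\}$. Hence $\beta(\cdot,t)$ converges there to a continuous function $f$. Moreover, $f\circ\delta_a=f+2a$, and $F-f\to0$ at infinity.
\end{lemma}

\begin{proof}
By Heintze's theorem \cite{Hei}, the group $M$ carries a left-invariant metric of negative curvature. So $(M,g)$ is Gromov hyperbolic. Let $x$ vary in a compact subset of $N\setminus\{0\}$, and let $t,t'\le0$. The distance from $(x,t)$ to $(0,t')$ is at least $|t-t'|$, and the distance from $(x,t)$ to $(0,t)$ grows linearly in $|t|$. Hence the broken geodesics with vertices $(x,t)$, $(x,0)$, $(0,0)$, $(0,t')$ are uniform quasi-geodesics. By the Morse lemma, the integral curve of $-\nabla b$ from $(x,t)$ meets a fixed compact set.

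It follows that $b(x,t)\to+\infty$ as $t\to-\infty$. Further, the right-invariant fields of $N$ are Killing fields, so the derivatives of $b$ along them are constant on this integral curve. Hence $d_xb$ is bounded. Now
$$
(\partial_tb)^2=1-G_t(d_xb,d_xb)=1-O(t^{2k}e^{2t}),
$$
and $\partial_tb$ must be close to $-1$. This proves the estimate. The last two assertions follow from \eqref{beta}.
\end{proof}

\begin{prop}\label{carnot}
The subspace $\n_1$ generates $\n$, and $D_2=0$. Thus $\n=\n_1\oplus\n_2\oplus\cdots$ is stratified. The function $f$ is invariant under the automorphisms $e^{aD_1}$, and under the automorphism $\sigma$ equal to $(-1)^j$ on $\n_j$.
\end{prop}

\begin{proof}
Put $\Phi(z)=\int_0^ze^{(1-h/2)a}da$. By \eqref{beta}, the function $\Psi=\Phi(\beta)$ satisfies $\partial_t^2\Psi-2\partial_t\Psi+\Delta_t\Psi=0$. For $\varphi\in C_c^\infty(N\setminus\{0\})$ this gives
\begin{equation}\label{res}
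\frac{d}{dt}\Bigl(e^{-2t}\int_N\varphi\,\partial_t\Psi\,dx\Bigr)=-e^{-2t}\int_N\Psi\,\Delta_t\varphi\,dx .
\end{equation}
As $t\to-\infty$, we have $\delta_t=t^ke^t\bigl(e^{tD_1}B_0+o(1)\bigr)$, where $B_0$ maps $\n$ onto $\mathfrak w=D_2^k\n_1$. Let $L$ be the mean of $\sum(B_0Y_i)^2$ over the compact closure of the group $\{e^{tD_1}\}$. It is the sum of the squares of a basis of $\mathfrak w$.

Integrate \eqref{res} over $[-T,0]$. By Lemma~\ref{bdry}, the left side gives $O(T^{2k})$. The right side gives
$$
-\frac{T^{2k+1}}{2k+1}\int_N\Phi(f)\,L\varphi\,dx+o(T^{2k+1}).
$$
Hence $L\Phi(f)=0$ on $N\setminus\{0\}$.

Suppose that $\mathfrak w$ generates a proper subgroup $N'$. The operator $L$ is tangent to the cosets $xN'$ and $f$ is continuous. So the equation holds on each coset that does not contain $0$. Such a coset is closed and noncompact, and $f\to+\infty$ at infinity. Thus $\Phi(f)$ attains its minimum on the coset without being constant, contrary to Proposition~\ref{bony}. Therefore $\mathfrak w$ generates $\n$. The derivation $D_2$ vanishes on $\mathfrak w$, so $D_2=0$ and $\mathfrak w=\n_1$.

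Let $\alpha$ be $e^{aD_1}$ or $\sigma$. It preserves $L$ and commutes with all $\delta_t$. The function $f\circ\alpha-f$ is $\delta_t$-invariant, so it attains its maximum $c$ on the connected set $N\setminus\{0\}$. Since $\Phi(f+c)$ is an affine function of $\Phi(f)$, the difference $\Phi(f+c)-\Phi(f\circ\alpha)$ is annihilated by $L$. It is nonnegative and has a zero. By Proposition~\ref{bony}, $f\circ\alpha=f+c$. Finally $c=0$, because $\alpha$ lies in a compact group.
\end{proof}

We want to pass from these symmetries of $f$ to symmetries of the metric. For $\re\nu>0$ put
$$
s=\tfrac h2+\nu,\qquad P_s=e^{-sb},\qquad\text{so that}\qquad\Delta P_s=\bigl(\nu^2-\tfrac{h^2}4\bigr)P_s .
$$
Let $\|x\|=\sum|x_j|^{1/j}$, where $x_j$ is the $\n_j$-component of $x$. By Lemma~\ref{bdry}, $e^{F(x)}$ is comparable to $(1+\|x\|)^2$. We assign degree $j$ to the coordinates on $\n_j$. For a polynomial $q$ of degree less than $2\re\nu$, the integrals
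$$
\mu_s(q)=\int_Ne^{-sF}q\,dx,\qquad Z(s)=\mu_s(1)
$$
converge absolutely.

\begin{lemma}\label{mom}
If $q\circ\delta_t=e^{\lambda t}q$ and $\re\lambda<2\re\nu$, then
\begin{equation}\label{rec}
\lambda(2\nu-\lambda)\,\mu_s(q)=\mu_s(\Delta_0q).
\end{equation}
Moreover, $Z(s)\ne0$ whenever $\re\nu>0$.
\end{lemma}

\begin{proof}
We have
$$
\int_NP_s\,q\,dx=e^{(h-s+\lambda)t}\mu_s(q),\qquad
\int_NP_s\,\Delta_tq\,dx=e^{(h-s+\lambda)t}\mu_s(\Delta_0q).
$$
Test the equation for $P_s$ against $q$ multiplied by a cut-off function, and dilate the cut-off to infinity. This gives \eqref{rec}.

Suppose that $Z(s)=0$. The operators $\delta_t$ are diagonalizable on polynomials, and $\Delta_0$ lowers the degree. By \eqref{rec} and induction, $\mu_s$ vanishes on all polynomials of degree at most $l$, where $l$ is the largest integer less than $2\re\nu$. For $\varphi\in C_c^\infty(N)$ consider the eigenfunction
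$$
\Psi(x,t)=\int_N\varphi(z)P_s(z^{-1}x,t)\,dz=e^{(h-s)t}\int_N\varphi\bigl(x(\delta_ty)^{-1}\bigr)e^{-sF(y)}dy .
$$
Its norm in $L^2(N)$ is $O(e^{(h/2-\re\nu)t})$. Choose $a$ with $\max(l,\re\nu)<a<2\re\nu$. The $L^2(N)$-valued function $z\mapsto\varphi(\cdot\,z^{-1})$ differs from its Taylor polynomial of degree $l$ by $O(\|z\|^a)$ on all of $N$. The Taylor polynomial contributes nothing to the integral. So the norm is also $O(e^{(h/2-\re\nu+a)t})$.

These two bounds show that $\Psi\in L^2(M)$. But the spectrum of $-\Delta$ lies in $[h^2/4,\infty)$, because $|\nabla t|=1$ and $\Delta t=-h$. Hence $\Psi=0$ for every $\varphi$, which is absurd.
\end{proof}

\begin{prop}\label{symm}
The automorphisms $e^{aD_1}$ and $\sigma$ preserve the inner product on $\n$.
\end{prop}

\begin{proof}
Let $\alpha$ be one of them. Pull the metric back by $(x,t)\mapsto(\alpha x,t)$, and mark the resulting objects with primes. Then $F'=F\circ\alpha$ and $Z'=Z$. By Lemma~\ref{bdry} and Proposition~\ref{carnot}, $F-F'\to0$ at infinity.

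Suppose that $\Delta_0\ne\Delta_0'$, and let $l\ge2$ be the lowest degree of a homogeneous component of $\Delta_0-\Delta_0'$. This operator annihilates the polynomials of degree less than $l$. So $\mu_s=\mu_s'$ on them, by \eqref{rec} and induction. There is a polynomial $q$ with $q\circ\delta_t=e^{\lambda t}q$ and $\re\lambda=l$ for which $(\Delta_0-\Delta_0')q$ is a constant $c\ne0$. For $2\nu=\lambda+\eta$ with $\eta>0$, formula \eqref{rec} gives
$$
\lambda\eta\,\bigl(\mu_s(q)-\mu_s'(q)\bigr)=c\,Z(s).
$$
The integrand on the left is $o(\|x\|^{-h-\eta})$ at infinity, uniformly for small $\eta$. So the left side tends to $0$ as $\eta\to0$. The right side tends to $cZ\bigl(\frac{h+\lambda}2\bigr)$, which is nonzero by Lemma~\ref{mom}.
\end{proof}

By Proposition~\ref{symm}, replacing $D$ with $D_0$ does not change the metric on $N\times\R$. {\bf From now on $D=D_0$}, and the sum of the odd layers $\n_j$ is orthogonal to the sum of the even ones. Layers of the same parity are not yet known to be orthogonal. We put $r=e^t$ and $\rho=e^{2t}$. Then $G_t$ is a polynomial in $\rho$ without constant term.

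\begin{lemma}\label{anal}
The function $\beta$ is real analytic in $(x,r)$ on $\bigl(N\times[0,\infty)\bigr)\setminus\{(0,0)\}$, including the points with $r=0$.
\end{lemma}

\begin{proof}
Only points $(x_0,0)$ with $x_0\ne0$ need attention. Near such a point $p=d_xb$ is bounded, and $\partial_tb=-\sqrt{1-G_t(p,p)}$. We use $r$ as the parameter on the integral curves of $\nabla b$. By \eqref{geod},
\begin{equation}\label{ode}
x^{-1}\frac{dx}{dr}=\frac{G_tp}{r\,\partial_tb},\qquad
\frac{dp}{dr}=\frac{p\circ\ad_{G_tp}}{r\,\partial_tb},\qquad
\frac{d\beta}{dr}=\frac{1+\partial_tb}{r\,\partial_tb}.
\end{equation}
The right sides are analytic in $(p,r)$ across $r=0$, and they are $O(r)$. Fix a small $r_0>0$, and label the curves by their positions $y$ at $r=r_0$. Then $x$ and $\beta$ are analytic in $(y,r)$ up to $r=0$, and one of the curves ends at $x_0$.

The field $e^{-hb}\nabla b$ has zero divergence. Its flux density through a level of $t$ is $e^{-h\beta}\partial_tb\,dx$, and this coefficient is bounded and bounded away from zero. So the Jacobian of $y\mapsto x$ does not vanish at $r=0$. The inverse function theorem completes the proof.
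\end{proof}

Next we turn this analyticity into a spectral restriction. Let $\pi$ be a unitary representation of $N$ on $L^2(\R^d)$ with the following two properties.
\begin{itemize}
\item For some $j\ge2$, the layer $\n_j$ acts by scalars, not all zero, and the higher layers act by zero.
\item Each $\pi(X)$, $X\in\n$, is the sum of a constant vector field and an imaginary polynomial of ordinary degree at most two.
\end{itemize}
Let $\chi$ be a {\it complex} linear form on $\n$ vanishing on $[\n,\n]$. We call the representation $\tau(x)=e^{i\chi(x)}\pi(x)$ {\bf admissible}.

\begin{prop}\label{noeig}
Let $\tau$ be admissible and $\re\nu>0$. If $\psi\in L^2(\R\times\R^d)$ satisfies
\begin{equation}\label{eig}
\partial_t^2\psi+\tau(\Delta_t)\psi=\nu^2\psi
\end{equation}
in the sense of distributions, then $\psi$ vanishes on a half-space $t<t_0$.
\end{prop}

\begin{proof}
The contragredient representation $\tau'=e^{-i\chi}\bar\pi$ is admissible too. For a Schwartz function $v$ on $\R^d$ put $m_v(t)=\int\psi(t,y)v(y)\,dy$. Then
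\begin{equation}\label{mv}
m_v''(t)-\nu^2m_v(t)=-m_{\tau'(\Delta_t)v}(t).
\end{equation}
In the following estimates for $m_v$, the constants are bounded by Schwartz seminorms of $v$. Since $\psi\in L^2$, equation \eqref{mv} shows that $m_v$ and $m_v'$ are bounded for $t\le0$ and grow at most exponentially for $t\ge0$. The coefficients of $\Delta_t$ are $O(e^{2t})$ as $t\to-\infty$. So a bound $O(e^{at})$ for all $m_v$ gives the bound $O(e^{(a+2)t})$ for the right side of \eqref{mv}. Applying variation of constants finitely many times, we get a tempered distribution $\phi$ such that
\begin{equation}\label{asym}
m_v=e^{\nu t}\bigl(\phi(v)+o(1)\bigr),\qquad m_v'=e^{\nu t}\bigl(\nu\phi(v)+o(1)\bigr)\qquad(t\to-\infty).
\end{equation}

We first prove that $\phi=0$. For real $\chi$ consider
$$
U(t)=e^{-ht/2}\int_NP_s(x,t)\,\tau'(x^{-1})v\,dx .
$$
By Lemma~\ref{anal} and homogeneity, $P_s=r^se^{-s\beta}$ and its derivatives are integrable over $N$. Applying $\tau'(X)$ to the integral amounts to applying $X$ to $P_s$. Hence
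\begin{equation}\label{U}
U''+\tau'(\Delta_t)U=\nu^2U .
\end{equation}
To continue $U$ to complex $\chi$, choose $W\in\n_j$ with $\tau'(W)=i$. Lemma~\ref{anal}, homogeneity, and compactness of the set $\|x\|+r=1$ give $c>0$ with the following property. The function $z\mapsto P_s(x+zW,t)$ is holomorphic for $|z|<2c(\|x\|+r)^j$, and there it is bounded by
$$
Cr^{\re s}(\|x\|+r)^{-2\re s}.
$$
The same holds for its $t$-derivatives. Put $\bar x=x_1+\dots+x_{j-1}$ and $R=c(\|\bar x\|+r)^j$. Shifting the contour on each line parallel to $W$, we obtain
\begin{equation}\label{shift}
U(t)=e^{-ht/2}\int_NP_s(x-iRW,t)\,e^{-R}\,\tau'(x^{-1})v\,dx .
\end{equation}
For complex $\chi$, every Schwartz seminorm of $\tau'(x^{-1})v$ is $O(e^{C\|\bar x\|})$. Since $j\ge2$, the integral \eqref{shift} converges in the Schwartz space and is entire in $\chi$. So it satisfies \eqref{U} for all $\chi$.

As $t\to+\infty$, the factor $e^{-R}$ makes $U$ and $U'$ decay faster than any exponential. As $t\to-\infty$, we substitute $x=\delta_ty$ in \eqref{shift}, apply dominated convergence, and shift the contour back. Since $\int_NP_s\,dx=e^{(h-s)t}Z(s)$, this gives
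$$
e^{\nu t}U(t)\to Z(s)v,\qquad e^{\nu t}U'(t)\to-\nu Z(s)v
$$
in the Schwartz space. By \eqref{mv} and \eqref{U}, the Wronskian $\int(U\partial_t\psi-\psi\,\partial_tU)\,dy$ does not depend on $t$. Its limit at $+\infty$ is $0$. By \eqref{asym}, its limit at $-\infty$ is $2\nu Z(s)\phi(v)$. Lemma~\ref{mom} now gives $\phi=0$.

Consequently, for $t\le0$,
$$
m_v(t)=-\int_{-\infty}^t\frac{\sinh\nu(t-a)}{\nu}\,m_{\tau'(\Delta_a)v}(a)\,da .
$$
Iterate this formula $n$ times, starting from the bound $O(e^{t\re\nu})$. The kernel is at most $(t-a)e^{(t-a)\re\nu}$ in modulus, so the integrations give a factor at most $e^{2nt}/(n!)^2$. Now let $v$ be a Hermite function. Each $\tau'(X)$ maps the span of the Hermite functions of degree at most $l$ into that of degree at most $l+2$, with norm $O(l+1)$. Hence
$$
|m_v(t)|\le C_v\,C^n\,\frac{(2n)!}{(n!)^2}\,e^{2nt},
$$
where $C$ does not depend on $v$ or $n$. If $4Ce^{2t}<1$, the right side tends to $0$ as $n\to\infty$. The Hermite functions are complete, so $\psi=0$ for these $t$.
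\end{proof}

\begin{prop}\label{step}
The algebra $\n$ is at most two-step nilpotent.
\end{prop}

\begin{proof}
We extend elements of $\n_j^*$ by zero on the other layers. In this proof $\n_j^*$ carries the inner product $G_0$, which we use to identify it with $\n_j$.

First we show that the form $\zeta([\cdot,\cdot])$ is nondegenerate on $\n_1$ for every unit $\zeta\in\n_2^*$. Suppose that its kernel contains a unit vector $X$. Let $\pi$ be the Schr\"odinger representation in which $\n_2$ acts by $i\zeta$, while this kernel and the layers $\n_j$, $j\ge3$, act by zero. For $\chi=i\eta X$ with $\eta\in\R$ we have
$$
\tau(\Delta_t)=\rho(\eta^2-H)-\rho^2,
$$
where $H$ is a harmonic oscillator. Let $Hv=\lambda v$ with $v\ne0$, and take $\eta^2=\lambda+4$. Then $\psi=e^{t-\rho/2}v$ is square integrable and solves \eqref{eig} with $\nu=1$. This contradicts Proposition~\ref{noeig}. So for $0\ne X\in\n_1$, the map $\zeta\mapsto\zeta([X,\cdot])$ embeds $\n_2^*$ into the annihilator of $X$. In particular,
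\begin{equation}\label{dims}
\dim\n_2<\dim\n_1 .
\end{equation}

Now suppose that there is a nonzero $\ell\in\n_3^*$. By \eqref{dims}, the space
$$
\mathfrak k=\{X\in\n_1\mid\ell([X,\n_2])=0\}
$$
is nonzero. Choose an orthonormal basis $X_1,\dots,X_m$ of $\n_1$ that begins with a basis of $\mathfrak k$. Since odd and even layers are orthogonal, there are $E=\sum E_aX_a\in\n_1$ and $\kappa>0$ such that
\begin{equation}\label{Gt}
G_t(\mu,\mu)=\rho\,|p+\varepsilon\rho E|^2+\rho^2|\zeta|^2+\kappa\varepsilon^2\rho^3
\end{equation}
for all $\mu=p+\zeta+\varepsilon\ell$ with $p\in\n_1^*$, $\zeta\in\n_2^*$ and $\varepsilon\in\R$. Let $w$ be a root of
\begin{equation}\label{w}
w^2+2E_1w+3\kappa=0 .
\end{equation}

We claim that {\bf $w$ is not real}. Otherwise, put $\mu=wX_1-E+\ell$ and $Y=G_0\mu\ne0$. The vector $Y$ has $\n_1$-component $wX_1\in\mathfrak k$ and no $\n_2$-component, so $\mu\circ\ad_Y=0$. By \eqref{Gt} and \eqref{w}, the derivative of $G_t(\mu,\mu)$ vanishes at $t=0$. Then \eqref{geod} shows that the orbit of $\exp(\R Y)$ through $(0,0)$ is a geodesic. By Lemma~\ref{crit}, the length of the corresponding Killing field is bounded away from zero. But this length at $(0,t)$ is $|\delta_{-t}Y|$, which tends to $0$ as $t\to+\infty$. The claim follows.

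For $\varepsilon>0$, the form $\varepsilon\ell$ defines a unitary character of the subgroup with Lie algebra $\mathfrak k\oplus[\n,\n]$. Let $\pi$ be the induced representation of $N$. It acts on functions of $y\in\mathfrak k^\perp\cong\R^d$, where $\mathfrak k^\perp\subset\n_1$, by
$$
\pi(X_a)=\partial_a+i\varepsilon q_a(y),\qquad
\pi(Y)=i\varepsilon\ell([y,Y])\ \ (Y\in\n_2),\qquad\pi|_{\n_3}=i\varepsilon\ell .
$$
Here $\partial_a=0$ if $X_a\in\mathfrak k$, and the $q_a$ are real quadratic forms independent of $\varepsilon$. Let $B(y)$ be the squared norm of $\ell([y,\cdot])\in\n_2^*$. By the definition of $\mathfrak k$, the form $B$ is positive definite.

Take $\chi=\varepsilon(wX_1-E)$. Then $\tau$ is admissible, and \eqref{Gt} and \eqref{w} give
\begin{equation}\label{split}
-\partial_t^2-\tau(\Delta_t)=\varepsilon^2(\kappa+w^2)+\mathcal A+2w\varepsilon^2\mathcal B,
\end{equation}
where
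\begin{align*}
\mathcal A&=-\partial_t^2-\rho\sum_a\bigl(\partial_a+i\varepsilon(q_a+(\rho-1)E_a)\bigr)^2
+\varepsilon^2\rho^2B+\varepsilon^2\kappa(\rho-1)^2(\rho+2),\\
\mathcal B&=\rho q_1+E_1(\rho-1)^2 .
\end{align*}
Since $\partial_1=0$, the nonnegative operator $\mathcal A$ dominates $-\partial_t^2+\varepsilon^2\mathcal V$, where
$$
\mathcal V=\rho\bigl(q_1+(\rho-1)E_1\bigr)^2+\rho^2B+\kappa(\rho-1)^2(\rho+2).
$$
Treating the regions $\rho\ge\frac12$ and $\rho\le\frac12$ separately, we find constants $c,C>0$ with
\begin{equation}\label{pot}
|\mathcal B|\le C\mathcal V,\qquad\mathcal V\ge c\min(t^2+|y|^2,1).
\end{equation}

In $\mathcal A+2w\varepsilon^2\mathcal B$ substitute $(t,y)\to\varepsilon^{-1/2}(t,y)$ and divide by $\varepsilon$. Call the result $H_\varepsilon$. As $\varepsilon\to\infty$, its coefficients converge locally uniformly to those of
$$
H_\infty=-\partial_t^2-\sum_a(\partial_a+2iE_at)^2+B+12\kappa t^2+2w(q_1+4E_1t^2).
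$$
Since $w$ is not real, there is $\omega\in\mathbb C$ with $\re\omega=1$ and $\re(\omega w)=0$. The symbol of $\omega H_\infty$ has positive definite real part. By Proposition~\ref{sjo}, $H_\infty^{-1}$ is compact and has a nonzero eigenvalue.

The real part of $\omega H_\varepsilon$ is the rescaled operator $\mathcal A$. By \eqref{pot}, it has a positive lower bound independent of $\varepsilon\ge1$, and its form controls the imaginary part. So the Lax--Milgram lemma gives uniformly bounded inverses $H_\varepsilon^{-1}$.

These inverses converge to $H_\infty^{-1}$ in norm. Indeed, let $\varphi_\varepsilon\to\varphi$ weakly in $L^2$ along a sequence $\varepsilon\to\infty$. The functions $\psi_\varepsilon=H_\varepsilon^{-1}\varphi_\varepsilon$ are bounded in $H^1_{\rm loc}$. By \eqref{pot}, the integrals $\int\min(t^2+|y|^2,\varepsilon)|\psi_\varepsilon|^2$ are bounded too. So the sequence is relatively compact in $L^2$. Any limit $\psi$ lies in the form domain of $H_\infty$ and solves $H_\infty\psi=\varphi$. Hence $\psi_\varepsilon\to H_\infty^{-1}\varphi$ in $L^2$. As $H_\infty^{-1}$ is compact, this implies convergence in norm.

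An isolated eigenvalue of finite multiplicity persists under perturbations of small norm. So for large $\varepsilon$ the operator \eqref{split} has a nonzero eigenfunction $\psi\in L^2$ with eigenvalue $\varepsilon^2(\kappa+w^2)+O(\varepsilon)$. The number $\kappa+w^2=-2\kappa-2E_1w$ is negative if $E_1=0$ and is not real otherwise. Therefore the eigenvalue equals $-\nu^2$ with $\re\nu>0$, and $\psi$ solves \eqref{eig}. By Proposition~\ref{noeig}, $\psi$ vanishes on a half-space. But the equation is elliptic with analytic coefficients, so $\psi=0$. This contradiction shows that $\n_3=0$.
\end{proof}

We are left with an {\bf orthogonal sum $\n=\n_1\oplus\n_2$}. If $\n_2=0$, then $M$ is a real hyperbolic space. Otherwise, let $m=\dim\n_1$, choose a unit vector $\zeta\in\n_2\cong\n_2^*$, and put $J=J_\zeta$.

The first two equations in \eqref{ode}, with the opposite sign of $\dot t=\partial_tb$, have a solution with $x=0$ and any given value of $p$ at $r=0$. Along this geodesic $x_1=O(r^2)$ and $x_2=O(r^4)$. So $\delta_{-t}x\to0$, and the distance from $(x,t)$ to $(0,t)$ tends to $0$ as $t\to-\infty$. Hence all these geodesics are integral curves of $\nabla b$. Since $\Delta b=h$, the volume spanned by their normal variation fields is proportional to $e^{hu}$.

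Take the geodesic with $p=\zeta$. After a shift of $u$ it satisfies
$$
e^{2t}=\sin\theta,\qquad e^{2u}=\tan\tfrac\theta2,\qquad d\theta=2e^{2t}du,\qquad0<\theta<\pi .
$$
It lies in the fixed point set $\n_2\times\R$ of the isometry $\sigma$, which has constant curvature $-4$. The variations of $p$ in $\n_2^*$ are tangent to this set, and contribute the factor $e^{2u\dim\n_2}=e^{(h-m)u}$ to the volume. A variation $q\in\n_1^*$ gives a field $\xi=\delta x_1$ of length $e^{-t}|\xi|$, normal to this set. By \eqref{geod},
$$
\frac{d\xi}{d\theta}=\tfrac12(q+J\xi),\qquad\xi(0)=0 .
$$
These fields must contribute a multiple of $e^{mu}$. Since $e^{u+t}=\sqrt2\sin\frac\theta2$, the determinant of $\int_0^\theta e^{aJ/2}da$ is proportional to $\sin^m\frac\theta2$. If $i\omega_1,\dots,i\omega_m$ are the eigenvalues of $J/2$, this means that
$$
\prod_{a=1}^m\frac{\sin(\omega_a\theta/2)}{\omega_a}=\sin^m\frac\theta2 ,
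$$
where a factor with $\omega_a=0$ is read as $\theta/2$. Both sides are entire in $\theta$. Comparing the position and the order of their first positive zeros, we get $|\omega_a|=1$ for all $a$. Thus $J_\zeta^2=-4\Id$ for every unit $\zeta\in\n_2$, and $M$ is a Damek--Ricci space with $c=1$.

This finishes the proof of Theorem~\ref{main}.

\end{document}
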